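\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ee}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mn}{\mathsf{n}}
\newcommand{\mnb}{\bar{\mathsf{n}}}
\newcommand{\ma}{\mathsf{a}}
\newcommand{\mw}{\mathsf{w}}
\newcommand{\muu}{\mathsf{u}}
\newcommand{\mt}{\mathsf{t}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
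\newcommand{\bs}{\backslash}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[]{Sharper Bounds for $\GL(3)\times\GL(2)$ Shifted Convolution Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_\pi(1,n)$ be the Fourier coefficients of a Hecke--Maass cusp form for $\SL(3,\Z)$. We show that their smooth shifted convolution of length $X$ with the divisor function is $O(X^{5/6+\ee})$ for all shifts $|h|\le X^{2/3}$, and $O(X^{14/15+\ee})$ for all shifts without restriction. The best exponent known before was $21/22$, due to Hu and L\"u. The same bounds hold with the divisor function replaced by the representation numbers of a positive definite binary quadratic form, or by the coefficients of a $\GL(2)$ cusp form.

The proof uses no circle method. We embed the square of the sum in a positive Hermitian form and apply Poisson summation over $3\times2$ integer matrices. For small shifts the dual expression has the same shape as the original one, which leads to a self-improving estimate. For large shifts we work modulo an auxiliary prime and bound a complete character sum as an operator.
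\end{abstract}

\maketitle

\section{Introduction}

A shifted convolution sum $\sum_{n\le X}\alpha(n)\beta(n+h)$ tests whether two arithmetic sequences behave independently under an additive shift. Power savings in such sums are a basic input for moments and subconvexity of $L$-functions. When both sequences come from $\GL(2)$, the delta method and spectral theory give strong results; see for instance \cite{BH,DFI}.

Much less is known for $\GL(3)\times\GL(2)$. The most accessible case is $\alpha=d_3$, where one can open the convolution and use the Kuznetsov formula. For smooth sums with a fixed shift, Topacogullari \cite{To} and Tang \cite{Ta} obtained in this way the error term $O(X^{5/6+\theta/3+\ee})$, with $\theta=7/64$.

No such decomposition exists for the normalized Fourier coefficients $\lambda_\pi(1,n)$ of a Hecke--Maass cusp form $\pi$ for $\SL(3,\Z)$. For $W,W_0\in C_c^\infty((0,\infty))$ and $X\ge1$, put
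\begin{align*}
S_\beta(h)=\sum_{m-n=h}\lambda_\pi(1,n)\beta(m)W\Big(\frac nX\Big)W_0\Big(\frac mX\Big).
\end{align*}
When $\beta$ comes from a cusp form, Munshi \cite{Mu} saved $X^{1/26}$ over the trivial bound $X^{1+\ee}$ by Jutila's circle method with factorable moduli. Xi \cite{Xi} raised the saving to $X^{1/22}$. Averages over the shift are studied in \cite{Le}. The divisor function is harder for Jutila's method because of its major arcs. This case was first solved by Blomer and Li \cite{BL}, with a saving of $X^{1/42}$. Hu and L\"u \cite{HL} then proved $S_d(h)\ll X^{21/22+\ee}$ for $1\le h\le X$. Our first theorem improves their bound for every shift.

\begin{theo}\label{T1}
Let $\pi$ be a Hecke--Maass cusp form for $\SL(3,\Z)$. For $X\ge1$, $h\in\Z$ and $\ee>0$, we have
\begin{align}\label{main}
S_d(h)\ll X^\ee\min\big(X^{5/6}+(X|h|)^{1/2},\ X^{14/15}\big).
\end{align}
The implied constant depends only on $\pi$, $\ee$, the supports of $W$ and $W_0$, and bounds for finitely many of their derivatives.
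\end{theo}

Thus the saving $1/22$ becomes $1/6$ for $|h|\le X^{2/3}$, and at least $1/15$ in all cases. The exponent $5/6$ is the one that the results quoted above for $d_3$ would reach with $\theta=0$.

Hu and L\"u also obtained the saving $1/22$ for the number $r(m,\mathcal Q)$ of representations of $m$ by a binary quadratic form $\mathcal Q$. Our argument covers this case, as well as the case of Munshi and Xi.

\begin{theo}\label{T2}
Let $\beta(m)=r(m,\mathcal Q)$ for a positive definite integral binary quadratic form $\mathcal Q$, or let $\beta(m)$ be the normalized Fourier coefficients of a holomorphic or Maass cusp form for some $\Gamma_1(L)$. Then \eqref{main} holds for $S_\beta(h)$, with a constant depending also on $\beta$.
\end{theo}

The first bound in \eqref{main} comes from the following estimate. It gives square-root cancellation in mean square as soon as $H\ge X^{2/3}$.

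\begin{theo}\label{T3}
Let $\beta=d$, or let $\beta$ be as in Theorem \ref{T2}. For $H\ge1$ we have
\begin{align*}
\sum_{|h|\le H}|S_\beta(h)|^2\ll X^\ee\big(HX+X^{5/3}\big).
\end{align*}
\end{theo}

One expects $S_\beta(h)\ll X^{1/2+\ee}$. We do not prove this, and we do not reach the exponent $5/6$ for shifts beyond $X^{2/3}$.

We now describe the proof. The sum $S_\beta(h)$ is a Fourier coefficient of a product $v=F\otimes f$ of automorphic functions on $\SL(3,\R)$ and $\SL(2,\R)$. The squares of all these coefficients occur in a positive form $\cB_X(v,v)$, obtained by integrating $|v|^2$ over closed orbits of $\SL(2,\R)\ltimes\R^2$. The shifts $|h|\le X/K$ are isolated by matrix coefficients of this form at $\diag(K^{-1},K)$. This use of positivity on a larger orbit follows ideas of Venkatesh \cite{Ve} and of Bernstein and Reznikov \cite{BR}.

The form $\cB_X$ is an integral of $|v|^2$ against a sum over $3\times2$ integer matrices. Poisson summation over such matrices is the classical way to continue Koecher's zeta function \cite{Ko}. The main observation is that it turns a matrix coefficient with parameters $(X,K)$ into $K^3/X$ times one of the same kind with parameters $(K^6/X,K)$. Combined with positivity, this improves any admissible exponent, and iteration leads to the self-dual point $K=X^{1/3}$. The recursion is in the spirit of Heath-Brown's proof of the quadratic large sieve \cite{HB}. The major arcs of $d(m)$ need no separate treatment, because the relevant Eisenstein series fails to be square-integrable only by logarithms.

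For large $h$ we instead isolate the residue class of $h$ modulo a prime $p\asymp X^{2/15}$. Poisson summation then produces a character sum over $3\times2$ matrices modulo $p$. For each multiplicative character it factors into orthogonal transforms on projective lines, so its operator norm can be bounded using only Gauss sums.

\section{Preliminaries}

We write $e(z)=e^{2\pi iz}$, $e_p(z)=e(z/p)$ and $\hat\phi(y)=\int\phi(x)e(-xy)\,dx$. The letters $\ee$ and $A$ denote an arbitrarily small and an arbitrarily large positive number, not always the same.

Put $G=\SL(3,\R)$, $\Gamma=\SL(3,\Z)$, $G_2=\SL(2,\R)$ and $\Gamma_2=\SL(2,\Z)$. We embed $G_2$ in the upper left corner of $G$. Fix $L\geq1$ and put $\Gamma'=\Gamma_1(L)$. Let
\begin{gather*}
\mn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \mnb(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad \ma(z)=\begin{pmatrix}1/z&0\\0&z\end{pmatrix},\quad \mw=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\\
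\muu(\bx)=\begin{pmatrix}I_2&\bx\\0&1\end{pmatrix},\qquad \mt(X)=\diag(X^{-1/6},X^{-1/6},X^{1/3}).
\end{gather*}
The bottom row of $\tau\in G_2$ is denoted by $c(\tau)$, and Haar measure is normalized by $d(\mn(x)\tau)=dx\,dc(\tau)$. For $g\in\SL(j,\R)$, let $\hgt(g)$ be the reciprocal of the length of a shortest nonzero vector of $g^{-1}\Z^j$. Groups act on functions by right translation, and derivatives are taken for this action.

\subsection{Preliminaries on automorphic functions}

Let $\cC$ be the space of smooth cuspidal functions on $\Gamma\bs G$ with all derivatives in $L^2$. For $F\in\cC$, we let $\cS(F)$ denote an $L^2$-Sobolev norm, whose order may depend on $\ee$ and $A$ and may change from line to line. The space $\cC$ is stable under complex conjugation and under $F\mapsto\tilde F$, where $\tilde F(g)=F(g^{-T})$. We use two standard facts:
\begin{align}
F(g)&\ll\cS(F)\hgt(g)^{-A},\label{decay}\\
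\langle\muu(\bx)F,F\rangle&\ll(1+|\bx|)^{-1+\ee}\cS(F)^2.\label{mixing}
\end{align}
The first is the rapid decay of cuspidal functions \cite[I.2]{MW}. The second holds because a unitary representation of $G$ without invariant vectors is tempered on $G_2$; see \cite[Chapter V]{HT} and \cite{Su}. For a row $\bc\in\Z^2$, put
\begin{align*}
F_\bc(g)=\int_{[0,1]^2}F(\muu(\bx)g)e(-\bc\bx)\,d\bx,\qquad F_k=F_{(0,k)}.
\end{align*}
Then $F_0=0$, and $F_{\bc\gamma}(g)=F_\bc(\gamma g)$ for $\gamma\in\Gamma_2$.

Let $\cF$ be the space of smooth functions on $\Gamma'\bs G_2$ all of whose derivatives are $O(\hgt^{1+\ee})$ for every $\ee>0$. Here $\cS(f)$ denotes $\max_{\deg D\le j}\sup|Df|\hgt^{-1-1/j}$ for some large $j$, where $D$ runs over monomials in a basis of the Lie algebra. On both spaces, translation by $g$ increases these norms by at most a factor $\|g\|^{O(1)}$.

Let $\cF_0$ consist of those $f\in\cF$ for which
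\begin{align}\label{F0}
f=\int_\R\phi(s)\,\mn(s)f\,ds\quad\text{for some $\phi$ with }\hat\phi\in C_c^\infty(\R\setminus\{0\}).
\end{align}
Every integral of this shape with $f\in\cF$ lies in $\cF_0$. Hence $\cF_0$ is a vector space, stable under derivatives and under the $\ma(z)$.

We call a sequence $\beta$ \emph{modular} if there are $f_0\in\cF$ and a smooth function $V_0\not\equiv0$ on $(0,\infty)$ such that
\begin{align}\label{modular}
\int_0^1f_0\big(\mn(x)\ma(X^{1/2})\big)e(-mx)\,dx=X^{-1/2}\beta(m)V_0(m/X)\qquad(m\ge1,\ X>0).
\end{align}

\begin{lemma}\label{test}
Let $\beta$ be modular. There are a smooth vector $F$ in the representation generated by $\pi$, and $f\in\cF_0$, such that for all $X>0$
\begin{align*}
F_1\big(\mn(x)\ma(X^{1/2})\mt(X)\big)&=X^{-1}\sum_n\lambda_\pi(1,n)W(n/X)e(-nx),\\
f\big(\mn(x)\ma(X^{1/2})\big)&=X^{-1/2}\sum_m\beta(m)W_0(m/X)e(mx).
\end{align*}
\end{lemma}

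\begin{proof}
The matrix $\ma(X^{1/2})\mt(X)$ is a scalar multiple of $\diag(1/X,1,1)$. By the Fourier expansion \cite[Chapter 6]{Go}, a suitable diagonal translate of the Maass form satisfies the first identity, with $n$ running over all nonzero integers and with a smooth weight $V$ that is not identically zero on $(0,\infty)$. Translation by $\ma(y^{1/2})\mt(y)$ replaces $V$ by $y^{-1}V(\cdot/y)$. Applying $\int\phi(s)\mn(s)\,ds$ multiplies $V$ by $\hat\phi$. A partition of unity now produces $W$. The same argument applied to $f_0$ produces $f$.
\end{proof}

\subsection{A positive Hermitian form}

For $F\in\cC$ and $f\in\cF$, let $v=F\otimes f$ be the function $F(g)f(\sigma)$ on $G\times G_2$, and put $\cS(v)=\cS(F)\cS(f)$. Similarly $v'=F'\otimes f'$. Elements of $G_2$ act on both factors, while $\muu(\bx)$ and $\mt(X)$ act only on the first. Let $\cM_r\subset G_2$ be the set of all $B$ such that $r^{1/2}B$ is integral. For $X>0$ define
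\begin{align*}
\cB_X(v,v')=\sum_{r\ge1}\frac1{r^3}\int_{\Gamma'\bs G_2}\sum_{B\in\Gamma_2\bs\cM_r}\int_{[0,1]^2}(v\overline{v'})\big(\muu(\bx)B\sigma\,\mt(X/r^3),\sigma\big)\,d\bx\,d\sigma.
\end{align*}
This form is positive semidefinite and invariant under $G_2$ and the $\muu(\bx)$.

For $g=\muu(\bx)B\sigma\mt(X/r^3)$, the lattice $g^{-1}\Z^3$ contains $X^{1/6}\sigma^{-1}\Z^2$. So \eqref{decay} gives $F(g)\ll\cS(F)(X^{1/6}/\hgt(\sigma))^\ee$. The function $\hgt(\sigma)^{2-\ee}$ is integrable, and $\#\Gamma_2\bs\cM_r\ll r^{1+\ee}$. Therefore
\begin{align}\label{trivial}
\cB_X(v,v)\ll(1+X)^\ee\cS(v)^2.
\end{align}

Consider functions $\xi(r,k,B,x)$ of $r,k\ge1$, $B\in\Gamma'\bs\cM_r$ and $x\in\R$, subject to $\xi(r,k,B,x+1)=\xi(r,k,B\mn(1),x)$. With the norm $\|\xi\|^2=\sum_{r,k,B}\int_0^1|\xi|^2dx$ they form the $L^2$-space of a union of circles. Let $\bh$ be the self-adjoint operator $(2\pi i)^{-1}r^3k^2\partial_x$ on this space, and let $E(H)$ be its spectral projection onto $[-H,H]$. Define
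\begin{align*}
\cW_X(v)(r,k,B,x)=r^{-3/2}z_{r,k}\,F_k\big(\mn(x)\ma(z_{r,k})\mt(X/r^3)\big)\,f\big(B\mn(x)\ma(z_{r,k})\big),
\end{align*}
where $z_{r,k}=(X/(r^3k^2))^{1/2}$. Directly from the definition, for $z>0$,
\begin{align}\label{equiv}
\begin{gathered}
\cW_X(\mn(s)v)=e(s\bh/X)\cW_X(v),\qquad\cW_X(\muu(\bx)v)=e(x_2)\cW_X(v),\\
\cW_X(\ma(z)v)=z^{-1}\cW_{Xz^2}(\mt(z^{-2})v).
\end{gathered}
\end{align}
For the vector $v$ given by Lemma \ref{test}, we have
\begin{align}\label{component}
\cW_X(v)(1,1,I_2,x)=X^{-1}\sum_hS_\beta(h)e(hx).
\end{align}

\begin{lemma}\label{fibre}
We have $\cB_X(v,v')=\int_{\R^2}\langle\cW_X(\tau v),\cW_X(\tau v')\rangle\,dc(\tau)$.
\end{lemma}

\begin{proof}
The substitution $(B,\sigma)\mapsto(B^{-1},B\sigma)$ turns the $r$-th term of $\cB_X$ into
\begin{align*}
\frac1{r^3}\int_{\Gamma_2\bs G_2}\int_{[0,1]^2}(F\overline{F'})\big(\muu(\bx)\sigma\mt(X/r^3)\big)\,d\bx\sum_{B\in\Gamma'\bs\cM_r}(f\overline{f'})(B\sigma)\,d\sigma.
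\end{align*}
Apply Parseval's identity in $\bx$. The nonzero frequencies are $(0,k)\gamma$ with $k\ge1$ and $\gamma\in\mn(\Z)\bs\Gamma_2$, so the $\sigma$-integral unfolds to $\mn(\Z)\bs G_2$. Finally write $\sigma=\mn(x)\ma(z_{r,k})\tau$, for which $d\sigma=z_{r,k}^2\,dx\,dc(\tau)$.
\end{proof}

\begin{lemma}\label{rescale}
Put $\varrho(z)=|z|^{-1/2-\ee}(1+|z|)^{-A}$. For $F\in\cC$ and $z>0$ there is $F^{(z)}\in\cC$ such that
\begin{align}\label{Fz}
\cW_X(\ma(z)v)=\cW_{Xz^2}(F^{(z)}\otimes f),\qquad\cS(F^{(z)})\ll\varrho(z)\cS(F).
\end{align}
Moreover, for all $\tau\in G_2$,
\begin{align}\label{Wbound}
\|\cW_X(\tau v)\|\ll(1+X)^\ee\varrho(|c(\tau)|)\cS(v).
\end{align}
\end{lemma}

\begin{proof}
Fix a Schwartz function $\varphi$ on $\R^2$ such that $\int\varphi(\bx)e(x_2)d\bx=1$ and $\hat\varphi$ vanishes near $0$. Put
\begin{align*}
F^{(z)}=z^{-1}\int\varphi(\bx)\muu(\bx)\mt(z^{-2})F\,d\bx.
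\end{align*}
The identity in \eqref{Fz} follows from \eqref{equiv}.

To differentiate $F^{(z)}$, move the differential operator past $\muu(\bx)$, which introduces polynomials in $\bx$. Order each monomial with the $\muu$-directions on the left, and remove these by partial integration. Moving the remaining directions past $\mt(z^{-2})$ multiplies each by $1$ or $z$. Thus every derivative of $F^{(z)}$ is a finite sum of terms
\begin{align*}
z^{j-1}\mt(z^{-2})\int\varphi_1(\bx)\muu(\bx/z)DF\,d\bx,\qquad j\ge0,
\end{align*}
where $\varphi_1$ is a Schwartz function whose moments all vanish. For $z\le1$ the integral has $L^2$-norm $\ll z^{1/2-\ee}\cS(F)$, by \eqref{mixing}. For $z\ge1$ its norm is $\ll z^{-A}\cS(F)$, by Taylor's formula. This proves \eqref{Fz}.

For $\tau=1$, the bound \eqref{Wbound} follows from \eqref{trivial}, Lemma \ref{fibre} and the Sobolev inequality for $(z,t)\mapsto\cW_X(\ma(z)\mnb(t)v)$ near $(1,0)$. In general $\tau\in\mn(\R)\ma(|c(\tau)|)\mathrm{SO}(2)$, and we apply \eqref{Fz}.
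\end{proof}

\subsection{Poisson summation over matrices}

Let $M_0=\binom{I_2}{0}$, a $3\times2$ matrix. Its stabilizer in $G$ is $\muu(\R^2)$, and $\sigma M_0=M_0\sigma$ for $\sigma\in G_2$. For $\Phi=v\overline{v'}$, the invariance of $\cB_X$ therefore lets us define a function on the real $3\times2$ matrices of rank two by
\begin{align}\label{Ddef}
D_\Phi(X^{1/6}g^{-1}M_0\sigma)=\cB_X(gF\otimes\sigma f,\,gF'\otimes\sigma f').
\end{align}
Put $\Theta_\Psi(g,\sigma)=\sum_{M\in\Z^{3\times2}}\Psi(g^{-1}M\sigma)$. Normalize Haar measure on $G$ so that $g\mapsto g^{-1}M_0$ carries the measure on $\muu(\R^2)\bs G$ to Lebesgue measure. If $\Psi$ is bounded and has compact support in the matrices of rank two, then
\begin{align}\label{unfold}
\int_{\Gamma'\bs G_2}\int_{\Gamma\bs G}\Phi\,\Theta_\Psi\,dg\,d\sigma=\int\Psi(M)D_\Phi(M)\,dM.
\end{align}
Indeed, the $\Gamma$-orbits of integer matrices of rank two are represented by $r^{1/2}M_0B$ with $B\in\Gamma_2\bs\cM_r$, and each has stabilizer $\muu(\Z^2)$. We unfold and replace $g$ by $B\sigma\mt(r^{-3})g$. This substitution has Jacobian $r^{-3}$ on $\muu(\R^2)\bs G$, and gives \eqref{unfold}.

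Fourier transforms on $\R^{3\times2}$ are taken for the pairing $\tr(M^TN)$. Put $\Psi^*(N)=\hat\Psi(N\mw^{-1})$ and $\tilde\Phi(g,\sigma)=\Phi(g^{-T},\sigma)$.

\begin{lemma}\label{poisson}
Let $\Omega$ and $\Omega^*$ be compact sets of matrices of rank two and norm at most $R$, where $R\ge1$. Let $\Psi$ be a Schwartz function such that $\Psi^*$ is supported in $\Omega^*$ and $|\Psi(M)|\le\lambda(1+|M|)^{-7}$ outside $\Omega$. Then
\begin{align*}
\int_\Omega\Psi D_\Phi=\int\Psi^*D_{\tilde\Phi}+O\big(\lambda R^{O(1)}\cS(v)\cS(v')\big).
\end{align*}
\end{lemma}

\begin{proof}
As $\sigma^{-T}=\mw\sigma\mw^{-1}$, Poisson summation gives $\Theta_\Psi(g,\sigma)=\Theta_{\Psi^*}(g^{-T},\sigma)$. Hence
\begin{align*}
\Theta_{\Psi\mathbf 1_\Omega}(g,\sigma)-\Theta_{\Psi^*}(g^{-T},\sigma)\ll\lambda(\hgt(g)\hgt(\sigma))^{O(1)}.
\end{align*}
Take $g$ in a Siegel set. The left side vanishes unless $\Z^2\sigma$ contains two independent vectors of length $\ll R\hgt(g)^{O(1)}$. In that case $\hgt(\sigma)\ll R\hgt(g)^{O(1)}$. Now integrate against $\Phi$, using \eqref{decay} and \eqref{unfold}.
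\end{proof}

\subsection{Analysis of character sums}

Let $p$ be a prime. Let $\bff$ be a function on the lines of $\Fp^2$, and $\bF$ a function on the flags of $\Fp^3$, both with the $\ell^2$-norm for counting measure. We write $\bF(x,m)$ for the value at $\langle x\rangle\subset\langle x,m\rangle$, and $\ell\wedge\ell'=\det(\ell,\ell')$.

For $M\in\Fp^{3\times2}$ of rank two and a nonzero row $c\in\Fp^2$, choose columns $x_M$ and $\ell_c$ with $\det(M,x_M)=1$ and $c\ell_c=1$. For $\eta\in\Fp$, put
\begin{align}\label{Qdef}
\begin{gathered}
L_c=\frac1{p^3}\sum_{\bu\in\Fp^2}\ \sum_{\substack{\ell\in\Fp^2\\c\ell=1}}e_p(c\bu+\eta\,\ell\wedge\ell_c)\,\bF(x_M+M\bu,M\ell)\,\bff(\ell),\\
Q_\eta(M)=Q_\eta(M;\bF,\bff)=\sum_{c\ne0}|L_c|^2.
\end{gathered}
\end{align}
Put $Q_\eta(M)=0$ if $M$ has smaller rank. The numbers $|L_c|$ do not depend on the choices. So $Q_\eta$ is invariant under the simultaneous action of $\SL(3,\Fp)\times\SL(2,\Fp)$ on $M$, $\bF$ and $\bff$.

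\begin{lemma}\label{charsum}
Let $\chi$ be a character modulo $p$ with $\chi^6\ne1$, and put $Q_\chi=\sum_\eta\chi(\eta)Q_\eta$. For every $N\in\Fp^{3\times2}$ we have
\begin{align*}
\Big|\sum_{M\in\Fp^{3\times2}}Q_\chi(M)e_p(\tr M^TN)\Big|\le p^{-1/2}\|\bF\|^2\|\bff\|^2.
\end{align*}
\end{lemma}

\begin{proof}
Fix a representative vector on each line of $\Fp^2$ and of $\Fp^3$. Open the square in \eqref{Qdef}. The sums over $\eta$ and $c$ give three Gauss sums $\tau(\chi)$, and we obtain
\begin{align*}
Q_\chi(M)=\frac{\tau(\chi)^3}{p^6}\sum_{\ell\ne\ell'}\bff(\ell)\overline{\bff(\ell')}\sum_{x_1,x_2}\bar\chi(D\mu\mu')\,\bF(x_1,m)\overline{\bF(x_2,m')}.
\end{align*}
Here $\ell,\ell'$ are representatives, $D=\ell\wedge\ell'$, $m=M\ell$ and $m'=M\ell'$. The vectors $x_i$ satisfy $\det(m,m',x_i)=D$, and $x_1-x_2=\mu m+\mu'm'$.

We now sum over $M$, that is, over $m$ and $m'$. Only $\mu\mu'\ne0$ contributes. Put $x_0=x_1-\mu m=x_2+\mu'm'$. The determinant condition becomes $\det(x_1,x_0,x_2)=\mu\mu'D$. Let $x,y,x'$ be the representatives proportional to $x_1,x_0,x_2$, write $x_0=\lambda y$, and put $\Delta=\det(x,y,x')$. Then
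\begin{align*}
m=ax+by,\qquad m'=a'x'+b'y,\qquad\lambda=-\frac D{aa'\Delta},\qquad\mu=-\frac\lambda b,\qquad\mu'=\frac\lambda{b'},
\end{align*}
with $a,b,a',b'\in\Fp^\times$. Conversely, each choice of independent $x,y,x'$ and of these four scalars arises exactly once. We have
\begin{gather*}
\bar\chi(D\mu\mu')=\chi(-bb')\chi^2(aa'\Delta)\bar\chi^3(D),\\
\tr M^TN=(n_{\ell'}\cdot m-n_\ell\cdot m')/D,\qquad n_\ell=N\mw\ell.
\end{gather*}
The sums over $a,b,a',b'$ are again Gauss sums. Thus the quantity to be estimated equals $p^{-5/2}|\Sigma|$, where
\begin{align*}
\Sigma=\sum_{\ell,\ell'}\sum_{x,y,x'}&\chi^3(\ell\wedge\ell')\chi^2(\Delta)\,\bar\chi\big((n_{\ell'}\cdot x)^2(n_{\ell'}\cdot y)(n_\ell\cdot x')^2(n_\ell\cdot y)\big)\\
&\times\bF(x,y)\overline{\bF(x',y)}\,\bff(\ell)\overline{\bff(\ell')}.
\end{align*}

Fix a normal vector $\nu_P$ for each plane $P\subset\Fp^3$, and define an area form on $P$ by $x\times y=(x\wedge_Py)\nu_P$. Let $P=\langle x,y\rangle$ and $P'=\langle x',y\rangle$. Since $(x\times y)\times(x'\times y)=-\Delta y$, we have
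\begin{align*}
\Delta=(x\wedge_Py)(x'\wedge_{P'}y)(\nu_P\wedge_y\nu_{P'})
\end{align*}
for an area form $\wedge_y$ on $y^\perp$. Therefore
\begin{align*}
\Sigma=\sum_y\sum_{P,P'\ni y}\sum_{\ell,\ell'}\chi^3(\ell\wedge\ell')\chi^2(\nu_P\wedge_y\nu_{P'})\,U(y,P,\ell')\,U'(y,P',\ell),
\end{align*}
where
\begin{align*}
U(y,P,\ell')=\overline{\bff(\ell')}\,\bar\chi(n_{\ell'}\cdot y)\sum_{\langle x\rangle\subset P}\chi^2(x\wedge_Py)\bar\chi^2(n_{\ell'}\cdot x)\bF(\langle x\rangle\subset P),
\end{align*}
and $U'$ is the same expression with $\bF$ and $\bff$ conjugated.

For a nontrivial character $\psi$, the matrix $(\psi(\ell\wedge\ell'))$ indexed by a projective line is $\sqrt p$ times a unitary matrix. Indeed, for $\ell_1\ne\ell_2$ the ratio $(\ell\wedge\ell_1)/(\ell\wedge\ell_2)$ takes each value in $\Fp^\times$ once. Applying this to the two kernels in $\Sigma$ gives $|\Sigma|\le p\|U\|\|U'\|$. Applying it in each plane $P$ gives $\|U\|^2,\|U'\|^2\le p\|\bF\|^2\|\bff\|^2$. The lemma follows.
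\end{proof}

\section{Proof of Theorem \ref{T1}}

We prove the two bounds in \eqref{main} separately, for an arbitrary modular sequence $\beta$.

\subsection{Estimation for small shifts}

For $0\le\kappa<1/3$, let $\mathrm H(\kappa)$ be the following assertion. For every $f\in\cF_0$ and $\ee>0$,
\begin{align*}
\|E(\delta X)\cW_X(F\otimes f)\|^2\ll_{f,\ee}(1+X)^\ee(\delta+X^{-\kappa})\cS(F)^2,
\end{align*}
uniformly in $F\in\cC$ and $X,\delta>0$. By \eqref{Wbound}, this inequality holds whenever $X\le1$ or $\delta\ge1$, and $\mathrm H(0)$ is true.

For $K\ge1$ we study the matrix coefficient
\begin{align*}
\cR_X(v,v';K)=K\,\cB_X(\ma(K)v,\mw v').
\end{align*}
In Lemma \ref{fibre} take $\tau=\left(\begin{smallmatrix}0&-1/z'\\z'&z/K\end{smallmatrix}\right)$, and put $\theta=z'/z$. Then
\begin{align*}
\tau\ma(K)=\mn\Big(-\frac K{zz'}\Big)\ma(z)\mnb\Big(\frac\theta K\Big),\qquad\tau\mw=\ma(z')\mnb\Big(-\frac1{\theta K}\Big).
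\end{align*}
With $\xi=\cW_X(\ma(z)\mnb(\theta/K)v)$ and $\xi'=\cW_X(\ma(z')\mnb(-1/(\theta K))v')$, this gives
\begin{align}\label{Rformula}
\cR_X(v,v';K)=\iint\Big\langle e\Big(-\frac{K\bh}{Xzz'}\Big)\xi,\,\xi'\Big\rangle\,dz\,dz'.
\end{align}
In particular, by \eqref{Wbound}, for all $f,f'\in\cF$ we have
\begin{align}\label{Rtrivial}
\cR_X(v,v';K)\ll(1+X)^\ee\cS(v)\cS(v').
\end{align}
In the rest of this subsection, $f,f'\in\cF_0$ are fixed, and implied constants may depend on them.

\begin{lemma}\label{step1}
Assume $\mathrm H(\kappa)$. For $X>0$ and $K\ge1$ we have
\begin{align*}
\cR_X(v,v';K)\ll(K+X)^\ee(K^{-1}+X^{-\kappa})\cS(F)\cS(F').
\end{align*}
\end{lemma}

\begin{proof}
We suppress Sobolev norms and factors $(K+X)^\ee$. For $|t|\le1$, the bound \eqref{Wbound} gives $\|\cW_X(\ma(z)(\mnb(t)-1)v)\|\ll|t|\varrho(z)$. Combine this with \eqref{Fz} and $\mathrm H(\kappa)$, applied to $\ma(-1)v$ if $z<0$. We get
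\begin{align}\label{local}
\|E(\delta X)\cW_X(\ma(z)\mnb(t)v)\|\ll\varrho(z)\Big(\frac{\delta^{1/2}}{|z|}+|t|+(Xz^2)^{-\kappa/2}\Big),
\end{align}
and likewise for $v'$. By symmetry it suffices to treat $|\theta|\ge1$ in \eqref{Rformula}.

First let $1\le|\theta|\le K$. Make a smooth dyadic partition $|zz'|\asymp Z$. On each piece put $\delta=ZK^{\ee-1}$ and $E=E(\delta X)$, and split $\xi=E\xi+(1-E)\xi$. For the second part, integrate by parts along the rays on which $\theta$ is constant. The operator $z\partial_z+z'\partial_{z'}$ replaces $v,v'$ by derivatives with bounded coefficients. It multiplies the exponential by $4\pi iK\bh/(Xzz')$, whose inverse has norm $O(K^{-\ee})$ on the range of $1-E$. By \eqref{Wbound}, these parts contribute $O(K^{-A})$ in total. By \eqref{local}, the remaining parts contribute
\begin{align*}
\ll\iint\varrho(z)\varrho(z')\Big(\Big|\frac\theta K\Big|^{1/2}+\frac{X^{-\kappa/2}}{|z|^\kappa}\Big)\Big(\frac1{|\theta K|^{1/2}}+\frac{X^{-\kappa/2}}{|z'|^\kappa}\Big)\,dz\,dz'.
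\end{align*}
Since $\kappa<1/3$ and $|\theta|^{1/2}\le K^{2\ee}|\theta|^{1/2-2\ee}$, all the integrals converge. The result is $\ll K^{-1}+X^{-\kappa}$.

Now let $|\theta|>K$, so that $|z|<|z'|/K$. Then $\ma(z)\mnb(\theta/K)$ lies in $\mn(\R)\ma(y)\mathrm{SO}(2)$ with $y\asymp|z'|/K$. Since $\mn(s)\ma(y)=\ma(y)\mn(sy^2)$, we obtain from \eqref{equiv} and \eqref{Wbound} that $\|\xi\|\ll\varrho(y)$ and $\|\bh\xi\|\ll Xy^2\varrho(y)$. Take $\delta=z'^2/K$. Then $\|(1-E(\delta X))\xi\|\ll\varrho(y)/K$. Applying \eqref{local} to $\xi'$, we see that this range contributes
\begin{align*}
\ll\int\frac{|z'|}K\,\varrho\Big(\frac{z'}K\Big)\varrho(z')\Big(K^{-1/2}+\frac{X^{-\kappa/2}}{|z'|^\kappa}\Big)dz'\ll K^{-1}+K^{-1/2}X^{-\kappa/2}.
\end{align*}
This is acceptable.
\end{proof}

The next lemma contains the duality $X\leftrightarrow K^6/X$.

\begin{lemma}\label{step2}
Assume $\mathrm H(\kappa)$. For $1\le K\le X^{1/3}$ we have
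\begin{align*}
\cR_X(v,v';K)\ll X^\ee\Big(\frac1K+\frac{K^3}X\Big(\frac{K^6}X\Big)^{-\kappa}\Big)\cS(F)\cS(F').
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{Rtrivial} we may assume that $X$ is large and $K\ge X^\ee$. We suppress $X^\ee\cS(F)\cS(F')$. Put $b=\ma(K^{1/2})$ and $\Phi=(bv)\overline{(b^{-1}\mw v')}$. For $Y\in\R^{3\times2}$, write
\begin{align*}
[Y]=\begin{pmatrix}Y_{11}&Y_{12}/K\\Y_{21}/K&Y_{22}\\Y_{31}/\sqrt K&Y_{32}/\sqrt K\end{pmatrix},\qquad\Delta(Y)=K\,D_\Phi(X^{1/6}[Y]).
\end{align*}
Suppose that the upper minor $d_Y=Y_{11}Y_{22}-Y_{12}Y_{21}/K^2$ has absolute value $\asymp1$. Let $g_Y^{-1}\in G$ be $[Y]$ completed by the column $(0,0,1/d_Y)^T$. By \eqref{Ddef},
\begin{align}\label{Delta}
\Delta(Y)=\cR_X\big(b^{-1}g_YbF\otimes f,\ \mw^{-1}bg_Yb^{-1}\mw F'\otimes f';K\big).
\end{align}
No positive power of $K$ occurs in $b^{-1}g_Y^{-1}b$ or in $bg_Y^{-1}b^{-1}$. So \eqref{Rtrivial} shows that $\Delta$ and each of its derivatives is $\ll(1+|Y|)^{O(1)}$.

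Let $Y(s,s')$ have $Y_{11}=Y_{22}=1$, $Y_{12}=s$, $Y_{21}=s'$ and third row zero. If we add $ss'/K^2$ to $Y_{11}$, then $[Y]$ becomes $M_0\mn(s/K)\mnb(s'/K)$. By \eqref{Ddef}, the value of $\Delta$ at that point is
\begin{align*}
\cR_X\big(F\otimes\mn(s)\mnb(s'/K^2)f,\ F'\otimes\mnb(-s/K^2)\mn(-s')f';K\big).
\end{align*}
Hence, by \eqref{Rtrivial}, for $|s|,|s'|\le K^{1/2}$ we have
\begin{align}\label{slice}
\Delta(Y(s,s'))=\cR_X(F\otimes\mn(s)f,F'\otimes\mn(-s')f';K)+O\Big(\frac{(1+|s|+|s'|)^{O(1)}}{K^2}\Big).
\end{align}

Choose an even $\phi$ such that \eqref{F0} holds for both $f$ and $f'$. Choose $\psi$ with $\hat\psi\in C_c^\infty(\R)$ equal to $1$ near $0$. Let $T=K^\eta$ for a small $\eta>0$, let $\psi_T(y)=T\psi(Ty)$, and put
\begin{align*}
\Psi_0(Y)=\psi_T(Y_{11}-1)\psi_T(Y_{22}-1)\psi_T(Y_{31})\psi_T(Y_{32})\,\phi(Y_{12})\phi(Y_{21}).
\end{align*}
Let $\mathcal Y$ be the box $|Y_{ii}-1|\le1/2$, $|Y_{3i}|\le1/2$, $|Y_{12}|,|Y_{21}|\le T$. Outside $\mathcal Y$ we have $\Psi_0(Y)\ll T^{-A}(1+|Y|)^{-A}$. Apply Taylor's formula in the first four variables of $\Psi_0$, noting that the higher moments of $\psi$ vanish. Then use \eqref{slice} and \eqref{F0}. This gives
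\begin{align}\label{recover}
\int_{\mathcal Y}\Psi_0(Y)\Delta(Y)\,dY=\cR_X(v,v';K)+O(1/K).
\end{align}

The map $Y\mapsto X^{1/6}[Y]$ has Jacobian $X/K^3$. Define $\Psi$ by $\Psi(X^{1/6}[Y])=K^3X^{-1}\Psi_0(Y)$, so that $\hat\Psi(N)=\hat\Psi_0(X^{1/6}[N])$. A direct computation gives the key identity
\begin{align*}
K\big[[Y]\mw^{-1}\big]=Y\mw^{-1}.
\end{align*}
With $X^*=K^6/X$, it follows that $\Psi^*((X^*)^{1/6}[Y])=\Psi_0^*(Y)$. The function $\Psi_0^*$ is bounded. On its support $|Y_{11}|\asymp|Y_{22}|\asymp1$ and $|Y|\ll T$, so $|d_Y|\asymp1$. Lemma \ref{poisson} applies with a negligible error, and $X^*/K^3=K^3/X$. Thus
\begin{align}\label{dual}
\int_{\mathcal Y}\Psi_0\Delta=\frac{K^3}X\int\Psi_0^*(Y)\,K\,D_{\tilde\Phi}\big((X^*)^{1/6}[Y]\big)\,dY+O(X^{-1}).
\end{align}

Inverse transposition interchanges $b$ and $b^{-1}$ and fixes $\mw$. Therefore
\begin{align*}
\tilde\Phi=(bv_*)\overline{(b^{-1}\mw v_*')},\qquad v_*=\big(\mw\overline{\tilde F'}\big)\otimes f,\quad v_*'=\big(\mw^{-1}\overline{\tilde F}\big)\otimes f'.
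\end{align*}
So $\tilde\Phi$ has the same shape as $\Phi$, with the same $f$ and $f'$. We use \eqref{Delta} for $\tilde\Phi$ and apply Lemma \ref{step1} at $X^*$. The integral on the right of \eqref{dual} is then $\ll T^{O(1)}(K^{-1}+(X^*)^{-\kappa})$. The exponent $O(1)$ does not depend on $\eta$, so we may choose $\eta$ with $T^{O(1)}\le X^\ee$. Together with \eqref{recover} and $K^3\le X$, this proves the lemma.
\end{proof}

\begin{prop}\label{small}
The assertion $\mathrm H(\kappa)$ holds for every $\kappa<1/3$. Consequently the bound of Theorem \ref{T3} holds for every modular $\beta$.
\end{prop}

\begin{proof}
Assume $\mathrm H(\kappa)$ and put $\kappa'=(1-\kappa)/(4-6\kappa)$. Then
\begin{align*}
0<1-3\kappa'=\frac{1-3\kappa}{4-6\kappa}\le\frac{1-3\kappa}2.
\end{align*}
It therefore suffices to deduce $\mathrm H(\kappa')$. By monotonicity in $\delta$, we may assume that $X$ is large and that $K_0=1/\delta$ lies in $[1,X^{\kappa'}]$. We suppress $X^\ee\cS(F)^2$.

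Let $T=X^\eta$ and $\omega_T(z)=T\omega(T(z-1))$. Here $\omega\in C_c^\infty(\R)$ is real, has integral $1$, and has vanishing moments of orders $1,\dots,\lceil1/\eta\rceil$. Put
\begin{align*}
F_\omega=\int\hat\omega_T(x)\muu(0,x)F\,dx,\qquad v_\omega=F_\omega\otimes f.
\end{align*}
Then $\cS(F_\omega)\ll T^{O(1)}\cS(F)$, and by \eqref{equiv}
\begin{align*}
\cW_X(\ma(z)\mnb(t)v_\omega)=\omega_T(z)\cW_X(\ma(z)\mnb(t)v).
\end{align*}
Write $\xi(z)=\cW_X(\ma(z)v)$ and
\begin{align*}
J(K)=\iint\omega_T(z)\omega_T(z')\Big\langle e\Big(-\frac{K\bh}{Xzz'}\Big)\xi(z),\xi(z')\Big\rangle\,dz\,dz'.
\end{align*}
We have $J(K)\ll1$ and $J(-K)=\overline{J(K)}$. For $K\ge1$, \eqref{Rformula} gives $J(K)=\cR_X(v_\omega,v_\omega;K)+O(1/K)$. If $\eta$ is small enough, Lemma \ref{step2} yields
\begin{align}\label{J}
J(K)\ll K^{-1}+K^{3-6\kappa}X^{\kappa-1}\qquad(1\le K\le K_0).
\end{align}

Take $\rho\in C_c^\infty((-1,1))$ with $\hat\rho\ge0$ on $\R$ and $\hat\rho\ge1$ on $[-1,1]$. Then
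\begin{align*}
\frac1{K_0}\int\rho\Big(\frac K{K_0}\Big)J(K)\,dK=\iint\omega_T(z)\omega_T(z')\Big\langle\hat\rho\Big(\frac{K_0\bh}{Xzz'}\Big)\xi(z),\xi(z')\Big\rangle\,dz\,dz'.
\end{align*}
Since each $y^j\hat\rho^{(j)}(y)$ is bounded, the inner product has bounded derivatives in $z$ and $z'$. By Taylor's formula the right side equals $\langle\hat\rho(K_0\bh/X)\xi(1),\xi(1)\rangle+O(1/X)$. Positivity and \eqref{J} now give
\begin{align*}
\|E(X/K_0)\xi(1)\|^2\ll K_0^{-1}+K_0^{3-6\kappa}X^{\kappa-1}\ll K_0^{-1},
\end{align*}
because $K_0\le X^{\kappa'}$. This proves $\mathrm H(\kappa')$. The last assertion follows from \eqref{component}, on taking $\delta=H/X$ and $\kappa=1/3-\ee$.
\end{proof}

\subsection{Estimation for large shifts}

Let $X$ be large and $0<|h|\ll X$. Choose a prime $p\asymp X^{2/15}$ with $p\nmid hL$. In this subsection $F$ is a smooth vector of $\pi$ and $f\in\cF$, and implied constants may depend on both. Put
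\begin{gather*}
\delta_2=\ma(p^{1/2}),\qquad\delta_3=\delta_2\mt(p^3)=\diag(p^{-1},1,p),\\
F^\natural(g)=\frac1p\sum_{j\bmod p}F(\delta_3\muu(pj,0)g),\qquad f^\natural(\sigma)=f(\delta_2\sigma).
\end{gather*}
The matrices $\muu(pj,0)$ represent the cosets of $\Gamma\cap\delta_3^{-1}\Gamma\delta_3$ in the group of those $\gamma\in\Gamma$ that are lower triangular modulo $p$. So $F^\natural$ is left invariant under this group, which is the stabilizer of the flag $\mathfrak f_0:\langle e_3\rangle\subset\langle e_3,e_2\rangle$. Similarly $f^\natural$ is invariant under the stabilizer in $\Gamma'$ of the line $\ell_0=\langle e_2\rangle$. We may thus define functions $\bF_g$ on flags and $\bff_\sigma$ on lines by
\begin{align*}
\bF_g(\gamma^{-1}\mathfrak f_0)=F^\natural(\gamma g)\quad(\gamma\in\Gamma),\qquad\bff_\sigma(\gamma^{-1}\ell_0)=f^\natural(\gamma\sigma)\quad(\gamma\in\Gamma').
\end{align*}

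\begin{lemma}\label{RS}
We have
\begin{align*}
\int_{\hgt(\sigma)^2\le p}\|\bff_\sigma\|^2d\sigma\ll p^{1+\ee},\qquad\int_{\Gamma\bs G}\|\bF_g\|^2\big(\hgt(g)+\hgt(g^{-T})\big)^2dg\ll p^{2+\ee}.
\end{align*}
\end{lemma}

\begin{proof}
Since $\hgt(\delta_2\sigma)\le p^{1/2}\hgt(\sigma)$, the first integral is at most $(p+1)\int_{\hgt\le p}|f|^2\ll p^{1+\ee}$.

For the second, lift $F\neq0$ to a cusp form $\varphi$ on $\mathrm{PGL}(3,\mathbb A)$ that is spherical at all finite places. Then $F^\natural$ lifts to
\begin{align*}
\varphi^\natural=\pi_p(\delta_3^{-1})\frac1p\sum_{j\bmod p}\pi_p(\muu(-j/p,0))\varphi,
\end{align*}
which is fixed by the lower triangular Iwahori subgroup at $p$. For $p\nmid j$ the matrix $\muu(j/p,0)$ lies in the double coset of $\delta_3$. By the Hecke relations, the spherical function there equals
\begin{align*}
\frac{p^2|\lambda_\pi(1,p)|^2-(p^2+p+1)}{p(p+1)(p^2+p+1)}.
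\end{align*}
The Satake parameters have absolute value at most $p^{2/5}$ \cite{LRS}, so this is $O(1/p)$. Hence $\|\varphi^\natural\|^2\ll\|\varphi\|^2/p$.

Let $\mathcal E(g,s)=\sum_{0\ne\nu\in\Z^3}|g^T\nu|^{-3s}$. For $s>1$, Rankin--Selberg unfolding \cite{JS} gives
\begin{align}\label{ratio}
\frac{\int|\varphi^\natural|^2\mathcal E(\cdot,s)}{\int|\varphi|^2\mathcal E(\cdot,s)}=\frac{Z(s)}{L_p(s,\pi\times\tilde\pi)},\qquad Z(s)=\int|W^\natural(g)|^2\mathbf 1_{\Z_p^3}(e_3^Tg)|\det g|_p^s\,dg.
\end{align}
Here $W^\natural$ is the Whittaker function of $\varphi^\natural$ at $p$, and the integral is over $\GL(3,\mathbb Q_p)$ modulo the upper unipotent group. For $s\ge1$ we have $L_p(s,\pi\times\tilde\pi)\asymp1$. Taking residues at $s=1$, we get $Z(1)\asymp\|\varphi^\natural\|^2/\|\varphi\|^2\ll1/p$.

The function $W^\natural$ is invariant under the principal congruence subgroup of level $p$. So on the support of the integrand of $Z(s)$, the Iwasawa coordinates satisfy $|a_1/a_2|_p\le p$, $|a_2/a_3|_p\le p$ and $|a_3|_p\le1$. Thus $|\det g|_p\le p^3$, and $Z(1+\ee)\ll p^{-1+3\ee}$.

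Now $\mathcal E(g,1+\ee)\gg\hgt(g^{-T})^2$. Also $\|\bF_g\|^2$ is $\asymp p^3$ times the mean of $|\varphi^\natural|^2$ over $g\GL(3,\Z_p)$. So \eqref{ratio} gives the claim for $\hgt(g^{-T})$. For $\hgt(g)$, apply the same argument to $\varphi(g^{-T})$ and $\varphi^\natural(g^{-T})$.
\end{proof}

Fix a smooth function $\Psi_1\ge0$, compactly supported in the matrices of rank two, with $\Psi_1(M_0)>0$. Put $X_1=X/p^3$ and $\Psi(M)=X_1^{-1}\Psi_1(X_1^{-1/6}M)$. For a bounded function $\omega\ge0$ on $\Gamma'\bs G_2$ and $\eta\in\Fp$, define
\begin{align*}
I_\eta(\omega)=\int_{\Gamma'\bs G_2}\int_{\Gamma\bs G}\omega(\sigma)\sum_{M\in\Z^{3\times2}}\Psi(g^{-1}M\sigma)\,Q_\eta(M;\bF_g,\bff_\sigma)\,dg\,d\sigma\ge0.
\end{align*}
Choose $g_M\in G$ smoothly in $M$, with $g_M^{-1}M_0=M$ and $g_{M_0}=1$. Unfolding as in \eqref{unfold}, we find that $I_\eta(\omega)$ is the integral against $\Psi_1(M)\,dM$ of
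\begin{align}\label{Iunfold}
\sum_{p\nmid r}\frac1{r^3}\int_{\Gamma'\bs G_2}\omega(\sigma)\sum_{B\in\Gamma_2\bs\cM_r}\int_{[0,1]^2}Q_\eta\big(r^{1/2}M_0B;\bF_{\muu(\bx)g},\bff_\sigma\big)\,d\bx\,d\sigma,
\end{align}
where $g=B\sigma\mt(X_1/r^3)g_M$.

\begin{lemma}\label{extract}
We have $|S_\beta(h)|^2\ll X^{2+\ee}p\sum I_h(\hgt^{-2})$. The sum is over a fixed finite set of pairs $(DF,D'f)$ of derivatives of the functions in Lemma \ref{test}.
\end{lemma}

\begin{proof}
Keep only $r=1$ in \eqref{Iunfold}. As a function of $\bx$, the sum $L_c$ in \eqref{Qdef} has frequencies $\bc/p$ with $\bc\equiv c\pmod p$. For $c=(0,1)$, $x_{M_0}=e_3$ and $\ell_c=e_2$, it equals
\begin{align*}
\frac1{p^3}\sum_{\bu,s\bmod p}e_p(-u_2-hs)\,F^\natural(\mn(s)\muu(\bu+\bx)g)\,f^\natural(\mn(s)\sigma).
\end{align*}
Its Fourier coefficient at $\bc=(0,1)$ is therefore
\begin{align}\label{coefficient}
\frac1p\sum_{s\bmod p}e_p(-hs)\,F_1(\delta_3\mn(s)g)\,f(\delta_2\mn(s)\sigma).
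\end{align}
For $\gamma\in\mn(\Z)\bs\Gamma'$, the coefficient at $\bc=(0,1)\gamma$ has the same modulus as \eqref{coefficient} at $(\gamma g,\gamma\sigma)$. We apply Bessel's inequality to these frequencies and unfold to $\mn(\Z)\bs G_2$.

Write $\sigma=\sigma_x\tau$ with $\sigma_x=\mn(x)\ma((X/p)^{1/2})$, so that $d\sigma=(X/p)\,dx\,dc(\tau)$. Then \eqref{coefficient} equals $X^{-1/2}\Lambda(x;\tau g_MF\otimes\tau f)$, where
\begin{align*}
\Lambda(x;v)=\frac1p\sum_{s\bmod p}e_p(-hs)\,\cW_X(v)\Big(1,1,I_2,\frac{x+s}p\Big).
\end{align*}
Restrict $M$ to a neighbourhood of $M_0$, and $\tau$ to lower triangular matrices near $1$. We obtain
\begin{align*}
\int_0^1\hgt(\sigma_x)^{-2}\iint|\Lambda(x;\tau g_MF\otimes\tau f)|^2\,dM\,dc(\tau)\,dx\ll p\,I_h(\hgt^{-2}).
\end{align*}
This holds for all derivatives of $F$ and $f$ as well. The Sobolev inequality in $(M,\tau)$ thus gives
\begin{align*}
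\int_0^1\hgt(\sigma_x)^{-2}|\Lambda(x;v)|^2\,dx\ll p\sum I_h(\hgt^{-2}).
\end{align*}
By \eqref{component}, we have $S_\beta(h)=X\int_0^1\Lambda(x;v)e(-hx/p)\,dx$. Moreover $\int_0^1\hgt(\sigma_x)^2dx\ll X^\ee$, as one sees from the constant term of the Eisenstein series for $\Gamma_2$ at $s=1+\ee$, which majorizes $\hgt^2$ up to a constant. The lemma follows by Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{mass}
We have $\sum_{\eta\bmod p}I_\eta(1)\ll X^\ee/p$.
\end{lemma}

\begin{proof}
By orthogonality in $\eta$,
\begin{align*}
\sum_\eta Q_\eta(M)=\frac1p\sum_{\ell\in\mathbb P^1(\Fp)}|\bff(\ell)|^2\sum_{c\ell\ne0}\Big|\frac1{p^2}\sum_\bu e_p(c\bu)\bF(x_M+M\bu,M\ell)\Big|^2.
\end{align*}
Insert this in \eqref{Iunfold} and unfold the sum over $\ell$. Then $\ell=\ell_0$, and $\sigma$ is taken modulo the stabilizer of $\ell_0$ in $\Gamma'$. Choose the representatives $B$ lower triangular. Since
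\begin{align*}
F^\natural(\muu(\bx)g)=\sum_{p\mid c_1}F_\bc(\delta_3g)\,e\Big(\frac{c_1x_1}{p^2}+\frac{c_2x_2}p\Big),
\end{align*}
the $c$-sum integrates over $\bx$ to $\sum_{p\mid c_1,\,p\nmid c_2}|F_\bc(\delta_3g)|^2$. Take $\delta_2\sigma$ and $\delta_2B\delta_2^{-1}$ as the new $\sigma$ and $B$. As $p\nmid r$, the new $B$ again represent $\Gamma_2\bs\cM_r$. The sum of \eqref{Iunfold} over $\eta$ becomes
\begin{align*}
\frac1p\sum_{p\nmid r}\frac1{r^3}\int_{(\Gamma'\cap\Gamma_0(p))\bs G_2}|f(\sigma)|^2\sum_B\sum_\bc\big|F_\bc(B\sigma\mt(X/r^3)g_M)\big|^2\,d\sigma,
\end{align*}
where $r^{1/2}\bc B$ is restricted to the nonzero multiples of $(0,1)$ modulo $p$. When we fold the integral to $\Gamma'\bs G_2$, this line is replaced by each of the $p+1$ lines once. So the expression is at most $p^{-1}\cB_X(g_MF\otimes f,g_MF\otimes f)$, and \eqref{trivial} completes the proof.
\end{proof}

\begin{prop}\label{large}
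For every modular $\beta$ and $h\ne0$, we have $S_\beta(h)\ll X^{14/15+\ee}$.
\end{prop}

\begin{proof}
The sum is empty unless $h\ll X$. Let $\omega=\hgt^{-2}\mathbf 1_{\hgt^2\le p}$, so that $\omega\ll1$ and $\hgt^{-2}\le\omega+1/p$. Put $I_\chi=\sum_\eta\chi(\eta)I_\eta(\omega)$. Since $p\nmid h$, we have $I_h(\omega)=(p-1)^{-1}\sum_\chi\bar\chi(h)I_\chi$. We use Lemma \ref{mass} for the term $1/p$ and for the at most six characters with $\chi^6=1$. This gives
\begin{align}\label{split}
I_h(\hgt^{-2})\ll X^\ee p^{-2}+\max_{\chi^6\ne1}|I_\chi|.
\end{align}

Put $R=pX_1^{-1/6}$, so that $R^6=p^9/X\asymp p^{3/2}$. By Poisson summation modulo $p$ and Lemma \ref{charsum},
\begin{align*}
\Big|\sum_M\Psi(g^{-1}M\sigma)Q_\chi(M;\bF_g,\bff_\sigma)\Big|\le\frac{\|\bF_g\|^2\|\bff_\sigma\|^2}{p^{13/2}}\sum_{N\in\Z^{3\times2}}\Big|\hat\Psi_1\Big(\frac{g^TN\sigma^{-T}}R\Big)\Big|.
\end{align*}
Let $a_1\le a_2$ and $b_1\le b_2\le b_3$ be the successive minima of $\sigma^{-1}\Z^2$ and $g^T\Z^3$. Then
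\begin{align*}
a_1^{-1}=\hgt(\sigma)\asymp a_2,\quad b_1^{-1}=\hgt(g^{-T}),\quad(b_1b_2)^{-1}\asymp\hgt(g),\quad b_1b_2b_3\asymp1.
\end{align*}
The $N$-sum runs over the tensor product of these lattices, which has an almost orthogonal basis of lengths $a_ib_j$. It is therefore
\begin{align*}
\ll\prod_{i,j}\Big(1+\frac R{a_ib_j}\Big)\ll\big(R^6\hgt(\sigma)^2+R^3\hgt(\sigma)^3\big)\big(\hgt(g)+\hgt(g^{-T})\big)^2.
\end{align*}
On the support of $\omega$ we have $\hgt(\sigma)\le p^{1/2}\ll R^3$, so the first bracket is $\ll R^6\hgt(\sigma)^2$. By Lemma \ref{RS},
\begin{align*}
I_\chi\ll p^{-13/2}R^6p^{3+\ee}=p^{11/2+\ee}/X.
\end{align*}
Combining this with \eqref{split} and Lemma \ref{extract}, we obtain
\begin{align*}
|S_\beta(h)|^2\ll X^{2+\ee}\Big(\frac1p+\frac{p^{13/2}}X\Big)\ll X^{28/15+\ee},
\end{align*}
as required.
\end{proof}

\subsection{The endgame}\label{endgame}

It remains to check that $d(m)$ is modular. Take $L=1$. The derivative at $s=1/2$ of the Eisenstein series for $\Gamma_2$ is a multiple of
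\begin{align*}
E_0(x+iy)=\sqrt y\,(\log y+c_0)+4\sqrt y\sum_{m\ge1}d(m)K_0(2\pi my)\cos(2\pi mx),
\end{align*}
for a constant $c_0$. Put $f_0(\sigma)=E_0(\sigma i)$. On the standard fundamental domain $\hgt(\sigma)^2=y$, so $f_0\ll\hgt^{1+\ee}$. By Harish-Chandra's theorem, an automorphic form equals its convolution with some function in $C_c^\infty(G_2)$. Hence all derivatives of $f_0$ obey the same bound, and $f_0\in\cF$. Since $\mn(x)\ma(X^{1/2})i=x+i/X$, the condition \eqref{modular} holds with $V_0(y)=2K_0(2\pi y)$.

Proposition \ref{small} with $H=1+|h|$ now gives the first bound in \eqref{main}. Proposition \ref{large} gives the second for $h\neq0$, and for $h=0$ it follows from the first.

So far $W$ and $W_0$ have been fixed. The sums are continuous bilinear forms in $(W,W_0)$ on the Fr\'echet spaces of smooth functions with given compact supports. By the uniform boundedness principle, the implied constants are controlled by finitely many derivatives. This proves Theorem \ref{T1}.

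\section{Proof of Theorems \ref{T2} and \ref{T3}}

By Propositions \ref{small} and \ref{large}, we only need to show that the sequences in Theorem \ref{T2} are modular. As in Section \ref{endgame}, it suffices to find an automorphic form $f_0\ll\hgt^{1+\ee}$ that satisfies \eqref{modular}.

The theta series $\vartheta(z)=\sum_{m\ge0}r(m,\mathcal Q)e(mz)$ is a holomorphic modular form of weight one for some $\Gamma_1(L)$ \cite[Chapter 10]{Iw}. Put $f_0(\sigma)=(c_1i+c_2)^{-1}\vartheta(\sigma i)$, where $c(\sigma)=(c_1,c_2)$. Since $\vartheta$ is holomorphic at every cusp, $f_0\ll\hgt$. The condition \eqref{modular} holds with $V_0(y)=e^{-2\pi y}$.

The lift of a cusp form to $\Gamma_1(L)\bs G_2$ is bounded. It satisfies \eqref{modular} with $V_0(y)=y^{(k-1)/2}e^{-2\pi y}$ if the form is holomorphic of weight $k$, and with $V_0(y)=K_{it}(2\pi y)$ if it is a Maass form with spectral parameter $t$. This proves both theorems.

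\end{document}
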